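\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{convention}[thm]{Convention}

\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\wn}[1]{\lVert #1\rVert_{w}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
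\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Her}{Her}
\DeclareMathOperator{\dist}{dist}

\title[The topology of pure state spaces]{The Topology of the Pure State Space of a Separable $C^*$-Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the pure state space of every separable, simple, non-elementary $C^*$-algebra is homeomorphic, in the weak$^*$ topology, to the Hilbert space $\ell^2$. In particular, the universal quantum state type of an infinite lattice takes contractible values. For an arbitrary separable $C^*$-algebra, we compare the pure state space with the primitive ideal space. The two always have the same path components and fundamental groups. They are weakly equivalent over every subset of the primitive ideal space exactly when every irreducible representation that meets the compact operators is a character. Under the Global Glimm Property, the homotopy type of the pure state space depends only on the primitive ideal space. Finally, we construct a continuous field of CAR algebras with no continuous field of pure states. This algebra also answers the Global Glimm Problem in the negative.
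\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A parametrized family of pure states of a quantum spin system is a weak$^*$ continuous map into the pure state space $\sP(\fA)$ of the quasi-local algebra $\fA$. Beaudry, Hermele, Moreno, Pflaum, Qi and Spiegel \cite{BHMPQS} assembled these spaces into the \emph{universal quantum state type} $\sP_\Gamma$ of a lattice $\Gamma$, and proved that $\sP(\fA)$ is simply connected for every UHF algebra $\fA$. Path connectedness follows from earlier work of Eilers \cite{Eilers}. They left open the higher homotopy groups, and also whether $\sP(\fA)$ is homotopy equivalent to its CW replacement.

The strongest later result known to us is due to Spiegel and Pflaum \cite{SP}. They showed that all homotopy groups of $\sP(\fA)$ vanish when $\fA$ is separable, simple, non-elementary and of real rank zero. Our first theorem removes the hypothesis on the real rank, weakens simplicity, and identifies the space up to homeomorphism.

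\begin{thm*}[\ref{thm:hilbert}]
Let $\fA$ be a separable $C^*$-algebra with a faithful irreducible representation whose image contains no nonzero compact operator. Then $\sP(\fA)$ is homeomorphic to $\ell^2$.
\end{thm*}

\begin{ex}
The theorem settles the case of separable simple algebras. Either $\fA$ is the algebra of compact operators on some $\cH$, and $\sP(\fA)$ is the projective space $\bP(\cH)$, or else $\sP(\fA)\cong\ell^2$. The second alternative includes the Jiang--Su algebra and $C^*_r(F_2)$, neither of which has real rank zero. The theorem also applies to the full group algebra $C^*(F_2)$, which is primitive and has no nontrivial projections \cite{Choi}.
\end{ex}

For a general algebra the ideals must play a role, as the commutative case shows. We therefore study the map
\[ q\colon \sP(\fA)\longrightarrow\Prim(\fA) \]
that sends a pure state to the kernel of its GNS representation.

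\begin{defn}
The map $q$ is \emph{soft} if the following holds for every Polish space $X$ and every closed subset $Y\subset X$. Given continuous maps $f\colon X\to\Prim(\fA)$ and $g\colon Y\to\sP(\fA)$ with $qg=f|_Y$, there is a continuous $\varphi\colon X\to\sP(\fA)$ with $\varphi|_Y=g$ and $q\varphi=f$. The map is \emph{$n$-soft} if this holds whenever $\dim X\leq n$.
\end{defn}

\begin{thm*}[\ref{thm:finite}]
For every separable $C^*$-algebra, $q$ is $2$-soft. Hence it is bijective on $\pi_0$ and $\pi_1$ and surjective on $\pi_2$. Moreover, the following are equivalent:
\begin{enumerate}[(a)]
\item every irreducible representation whose image contains a nonzero compact operator is one-dimensional;
\item $q$ is $n$-soft for every $n$;
\item $q$ is $3$-soft;
\item $q^{-1}(T)\to T$ is a weak homotopy equivalence for every $T\subset\Prim(\fA)$.
\end{enumerate}
\end{thm*}

In particular, the simple connectivity proved in \cite{BHMPQS} holds for every separable primitive $C^*$-algebra. Condition (a) holds if $\fA$ is \emph{nowhere scattered}, meaning that no irreducible representation has a nonzero compact operator in its image.

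It is natural to ask whether the restriction to finite-dimensional parameter spaces can be removed. The answer involves the \emph{Global Glimm Property} of Kirchberg and R{\o}rdam \cite{KR}: for every $a\in\fA_+$ and $\varepsilon>0$ there is $r\in\overline{a\fA a}$ such that $r^2=0$ and $(a-\varepsilon)_+$ lies in the closed ideal generated by $r$.

\begin{thm*}[\ref{thm:soft} and \ref{thm:converse}]
If a separable $C^*$-algebra has the Global Glimm Property, then $q$ is soft. If $\fA$ is separable and nowhere scattered and $\Prim(\fA)$ is Hausdorff, then the Global Glimm Property, softness of $q$, and the existence of a continuous section of $q$ are equivalent.
\end{thm*}

The Global Glimm Property implies that $\fA$ is nowhere scattered, and the \emph{Global Glimm Problem} asks for the converse. The converse is known, for instance, in real rank zero, in stable rank one, and for a finite-dimensional Hausdorff primitive ideal space; see \cite{TV} for the history. We show that it fails in general. We are not aware of an earlier counterexample.

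\begin{thm*}[\ref{thm:example}]
There is a separable, unital, nuclear $C^*$-algebra $\fA$ with $\Prim(\fA)\cong\prod_{i\geq1}\R P^{2^{i-1}}$, all of whose primitive quotients are the CAR algebra, with the following properties. It is nowhere scattered but does not have the Global Glimm Property. The weak equivalence $q$ has no section, even up to homotopy.
\end{thm*}

Several of our tools come from earlier work. The first theorem combines Glimm's lemma on vector states with Toru\'nczyk's characterization of $\ell^2$. It is analogous to the theorem of Lindenstrauss, Olsen and Sternfeld \cite{LOS} on the extreme points of the Poulsen simplex. Michael's selection theorems were applied to the homotopy of pure states in \cite{SP}, and to fields of states in, for example, \cite{HK}. The separation result behind the third theorem (Theorem \ref{thm:separation}) was proved for purely infinite algebras in \cite{OAI}. From that paper we take the idea of tilting a hereditary subalgebra into a graph and iterating the resulting gain. Like \cite{OAI}, we also use ideal cutoffs and the scaling elements of Blackadar and Cuntz \cite{BC}. The base space and the characteristic class computation in the last theorem come from Dranishnikov's example of a map without two disjoint multivalued sections \cite{Dra}.

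\begin{rem}
Two questions are left open. We do not prove that softness of $q$ forces the Global Glimm Property for a nowhere scattered algebra whose primitive ideal space is not Hausdorff. And when condition (a) fails, we do not compute $\pi_n\sP(\fA)$ for $n\geq2$.
\end{rem}

\begin{convention}
Unless stated otherwise, $\fA$ is a nonzero separable $C^*$-algebra, $\widetilde\fA$ is obtained from it by adjoining a unit, and ideals are closed and two-sided. Let $\sQ(\fA)$ be the compact convex set of positive functionals of norm at most one. Its extreme points are $0$ and the pure states. Fix a dense sequence $(a_n)_{n\geq1}$ in the self-adjoint part of the unit ball. The norm
\[ \wn{\omega}=\sum_{n\geq 1}2^{-n}|\omega(a_n)| \]
on $\fA^*$ induces the weak$^*$ topology on $\sQ(\fA)$, and all distances between functionals refer to it.

We often omit the name of a representation, writing $\omega_{\xi,\eta}(a)=\ip{\xi}{a\eta}$ and $\omega_\xi=\omega_{\xi,\xi}$. For $a\in\fA_+$ we put $\Her(a)=\overline{a\fA a}$ and let $p_a\in\fA^{**}$ be the support projection. Thus $p_a\cH=\overline{a\cH}$ in every representation. For each $J\in\Prim(\fA)$ we fix an irreducible representation $(\pi_J,\cH_J)$ with kernel $J$.

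We use the following standard facts freely \cite{Dix,Ped}. The space $\sP(\fA)$ is Polish, $\Prim(\fA)$ is a second countable $T_0$ space, and $q$ is a continuous open surjection. Primitive ideals are prime. The function $J\mapsto\|a+J\|$ is lower semicontinuous, and $\{J:\|a+J\|\geq\varepsilon\}$ is compact for $\varepsilon>0$. Compact sets are not assumed to be Hausdorff or closed. The topological theorems we need are stated in Appendix \ref{sec:appendix}.
\end{convention}

\section{Vector states and the Hilbert space theorem}\label{sec:hilbert}

In this section we show that, in the absence of compact operators, any continuous family of states is close to a continuous family of vector states in one irreducible representation. The first theorem follows from this.

\subsection{Approximation by vector states}

Call $J\in\Prim(\fA)$ \emph{antiliminal} if $\pi_J(\fA)$ contains no nonzero compact operator. Otherwise $\pi_J(\fA)$ contains all compact operators, and $\pi_J$ is, up to equivalence, the only irreducible representation with kernel $J$ \cite[4.1.10]{Dix}.

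Let $\sV_J$ be the set of vector states of $\pi_J$, and put
\[ \sS_J=\{\rho\circ\pi_J:\rho\text{ is a state of }\pi_J(\fA)+\C1\}. \]
This is a compact convex subset of $\sQ(\fA)$. Its members vanish on $J$, and it contains every state that vanishes on $J$. Hence $\sV_J\subset q^{-1}(J)\subset\sS_J$.

Suppose that $J$ is antiliminal. A compact operator in $\pi_J(\fA)+\C1$ annihilates $\pi_J(\fA)$, so it is zero. Glimm's lemma \cite[Lemma 1.4.11]{BO} therefore gives, for each $\rho\in\sS_J$, an orthonormal sequence $(\eta_k)$ in $\cH_J$ with $\omega_{\eta_k}\to\rho$. In particular, $\sS_J$ is the closure of $\sV_J$, and also of $q^{-1}(J)$.

\begin{lem}\label{lem:vector}
Let $J$ be antiliminal and let $Z$ be separable and metrizable. Given continuous maps $\rho\colon Z\to\sS_J$ and $\varepsilon\colon Z\to(0,1]$, there is a norm continuous map $\xi$ from $Z$ to the unit sphere of $\cH_J$ such that
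\[ \wn{\omega_{\xi(z)}-\rho(z)}<\varepsilon(z)\qquad(z\in Z). \]
If $Z$ is a disjoint union of open sets $Z_n$, we can arrange that $\xi(Z_m)\perp\xi(Z_n)$ for $m\neq n$.
\end{lem}

\begin{proof}
Choose a locally finite open cover $(U_i)_{i\geq1}$ of $Z$, elements $\rho_i\in\sS_J$ and numbers $\varepsilon_i>0$ such that $\wn{\rho(z)-\rho_i}<\varepsilon_i$ and $3\varepsilon_i<\varepsilon(z)$ for $z\in U_i$. If sets $Z_n$ are given, take each $U_i$ inside one of them.

We choose orthonormal vectors $\xi_1,\xi_2,\dots$ recursively so that
\[ \wn{\omega_{\xi_j}-\rho_j}<\varepsilon_j,\qquad \wn{\omega_{\xi_i,\xi_j}}<4^{-j}\varepsilon_j\quad(i<j). \]
To find $\xi_j$, take an orthonormal sequence $(\eta_k)$ with $\omega_{\eta_k}\to\rho_j$. It tends weakly to zero, so $\ip{\xi_i}{\eta_k}\to0$ and $\wn{\omega_{\xi_i,\eta_k}}\to0$ for each $i<j$. For large $k$, the normalized projection of $\eta_k$ onto $\{\xi_1,\dots,\xi_{j-1}\}^\perp$ will do.

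Let $(t_i)$ be a partition of unity with $t_i=0$ outside $U_i$, and set $\xi(z)=\sum_it_i(z)^{1/2}\xi_i$. Then
\[ \omega_{\xi(z)}-\rho(z)=\sum_it_i(z)\bigl(\omega_{\xi_i}-\rho(z)\bigr)+\sum_{i\neq j}\bigl(t_i(z)t_j(z)\bigr)^{1/2}\omega_{\xi_i,\xi_j}. \]
Put $\delta=\max\{\varepsilon_i:z\in U_i\}$. Since $\sum_j(j-1)4^{-j}=1/9$, the right side has $\wn{\cdot}$-norm at most $2\delta+2\delta/9<\varepsilon(z)$. The orthogonality statement is clear from the construction.
\end{proof}

\begin{lem}\label{lem:AR}
Let $J$ be antiliminal, let $\sV_J\subset E\subset\sS_J$, and let $V$ be a nonempty, convex, relatively open subset of $\sS_J$. Then $V\cap E$ is an absolute retract. In particular, it is contractible.
\end{lem}

\begin{proof}
Let $Y$ be a closed subset of a separable metric space $X$, and let $g\colon Y\to V\cap E$ be continuous. Dugundji's theorem extends $g$ to $\rho\colon X\to V$. Apply Lemma \ref{lem:vector} on $X\setminus Y$ with
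\[ \varepsilon(x)=\min\{1,\ \dist(x,Y),\ \dist(\rho(x),\sS_J\setminus V)\}. \]
The map equal to $g$ on $Y$ and to $\omega_{\xi(x)}$ elsewhere is continuous and takes values in $V\cap E$.
\end{proof}

\subsection{The homeomorphism type}

It remains to verify Toru\'nczyk's discrete approximation property. We mix a family of pure states with a small amount of a fixed mixed state, and then return to pure states with increasing accuracy. The resulting families can only accumulate at non-extreme points.

\begin{thm}\label{thm:hilbert}
Let $\fA$ be a separable $C^*$-algebra with a faithful irreducible representation whose image contains no nonzero compact operator. Then $\sP(\fA)$ is homeomorphic to $\ell^2$.
\end{thm}

\begin{proof}
The ideal $0$ is antiliminal and $\sV_0\subset\sP(\fA)\subset\sS_0$. By Lemma \ref{lem:AR}, $\sP(\fA)$ is a Polish absolute retract.

Let $\mathcal U$ be an open cover of $\sP(\fA)$, and let $f\colon\coprod_{n\geq1}[0,1]^n\to\sP(\fA)$ be continuous. For $\omega\in\sS_0$, let $\delta(\omega)$ be the supremum of those $r\in[0,1]$ for which the pure states at distance less than $r$ from $\omega$ all lie in a single member of $\mathcal U$. The function $\delta$ is $1$-Lipschitz, and it is positive on $\sP(\fA)$. Fix a non-extreme point $\sigma\in\sS_0$ and put
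\[ \rho(z)=(1-t(z))f(z)+t(z)\sigma,\qquad t(z)=\delta(f(z))/8. \]
Lemma \ref{lem:vector} gives a map $g=\omega_\xi$ with $\wn{g(z)-\rho(z)}<\delta(f(z))/2n$ on $[0,1]^n$, such that different cubes use orthogonal vectors. Then $\wn{g(z)-f(z)}<\delta(f(z))$, so $g$ is $\mathcal U$-close to $f$. Orthogonal unit vectors in an irreducible representation define different states, so the compact sets $g([0,1]^n)$ are pairwise disjoint.

Suppose that this family is not locally finite in $\sP(\fA)$. Then there are $z_k\in[0,1]^{n_k}$ with $n_k\to\infty$ and $g(z_k)\to\omega\in\sP(\fA)$. It follows that $\rho(z_k)\to\omega$. After passing to a subsequence, $f(z_k)\to\psi\in\sS_0$, and
\[ \omega=(1-t)\psi+t\sigma,\qquad t=\delta(\psi)/8. \]
If $t>0$, purity of $\omega$ gives $\omega=\sigma$, which is impossible. If $t=0$, then $\psi=\omega$ is pure, so $\delta(\psi)>0$, which is again impossible. The family is therefore discrete, and Theorem \ref{thm:torunczyk} applies.
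\end{proof}

In the notation of \cite{BHMPQS}, $\sP_\Gamma(\cH)$ is the pure state space of the spin system with single-site Hilbert space $\cH$. The space $\sP_\Gamma(\cH^{\otimes\infty})$ is the colimit of the spaces $\sP_\Gamma(\cH^{\otimes i})$ along the closed embeddings given by stacking with a fixed product state.

\begin{cor}
Let $\Gamma$ be countably infinite and $2\leq\dim\cH<\infty$. Then $\sP_\Gamma(\cH)\cong\ell^2$, and $\sP_\Gamma(\cH^{\otimes\infty})$ is contractible. Hence both spaces are homotopy equivalent to their CW replacements, and the loop-spectrum of the universal quantum state type is trivial.
\end{cor}

\begin{proof}
Each $\sP_\Gamma(\cH^{\otimes i})$ is an absolute retract by Theorem \ref{thm:hilbert}, so a contraction of one term extends to a contraction of the next. These contractions assemble to one of the colimit, because colimits commute with $-\times[0,1]$.
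\end{proof}

\begin{rem}
Separability cannot be dropped. Let $M$ be the hyperfinite $\mathrm{II}_1$ factor. Weak$^*$ convergent sequences in $M^*$ converge weakly \cite{Pfi}, so a path of pure states is continuous when evaluated on central projections of $M^{**}$. It therefore stays in one unitary equivalence class. Each class has cardinality at most $2^{\aleph_0}$, whereas $M\supset\ell^\infty$ has $2^{2^{\aleph_0}}$ pure states. Thus $\sP(M)$ is not path connected.
\end{rem}

\section{Finite-dimensional families of pure states}\label{sec:finite}

We now allow $\fA$ to be any separable $C^*$-algebra. The aim is to understand the fibers of $q$ locally, in a way that is uniform over $\Prim(\fA)$.

\subsection{Slices of the fibers}

A \emph{slice} is a set of the form $\{\omega\in\sQ(\fA):\omega(a)>\gamma\}$ with $a=a^*\in\fA$ and $\gamma\in\R$. The whole of $\sQ(\fA)$ is a slice. By Choquet's lemma, the slices containing an extreme point of $\sQ(\fA)$ form a neighborhood basis at that point.

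\begin{lem}\label{lem:slice}
Let $V$ be a slice that meets $q^{-1}(J)$. If $J$ is antiliminal, then $V\cap q^{-1}(J)$ is contractible. Otherwise $q^{-1}(J)\cong\bP(\cH_J)$, and $V\cap q^{-1}(J)$ deformation retracts onto the projective space of a nonzero closed subspace of $\cH_J$. In both cases it is simply connected.
\end{lem}

\begin{proof}
The first statement is Lemma \ref{lem:AR}. In the second case, $[\xi]\mapsto\omega_\xi$ is a continuous bijection $\bP(\cH_J)\to q^{-1}(J)$. Its inverse is continuous because $\pi_J(\fA)$ contains the rank one projections.

The slice corresponds to $\{[\xi]:\ip{\xi}{T\xi}>0\}$, where $T=\pi_J(a)-\gamma$. Let $\cH_+$ be the spectral subspace of $T$ for $(0,\infty)$, and write $\xi=\xi_++\xi_-$ with $\xi_+\in\cH_+$ and $\xi_-\perp\cH_+$. For $0\leq t\leq1$,
\[ \ip{\xi_++t\xi_-}{T(\xi_++t\xi_-)}\geq\ip{\xi}{T\xi}. \]
Hence $[\xi_++t\xi_-]$ defines a deformation retraction onto $\bP(\cH_+)$.
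\end{proof}

\subsection{The lifting theorem}

\begin{thm}\label{thm:finite}
For every separable $C^*$-algebra, $q$ is $2$-soft. Hence it is bijective on $\pi_0$ and $\pi_1$ and surjective on $\pi_2$. Moreover, the following are equivalent:
\begin{enumerate}[(a)]
\item every irreducible representation whose image contains a nonzero compact operator is one-dimensional;
\item $q$ is $n$-soft for every $n$;
\item $q$ is $3$-soft;
\item $q^{-1}(T)\to T$ is a weak homotopy equivalence for every $T\subset\Prim(\fA)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $X$ be Polish and let $f\colon X\to\Prim(\fA)$ be continuous. Put
\[ E=\{(x,\varphi)\in X\times\sP(\fA):q(\varphi)=f(x)\},\qquad\Phi(x)=\{x\}\times q^{-1}(f(x)). \]
Let $(U_k)$ be a countable base of $\Prim(\fA)$. Then $q(\varphi)=f(x)$ if and only if, for each $k$, either both points lie in $U_k$ or neither does. Each of these conditions defines the union of an open and a closed subset of $X\times\sP(\fA)$. So $E$ is a $G_\delta$, and hence is completely metrizable.

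The sets $\Phi(x)$ are nonempty and closed in $E$, and $\Phi$ is lower semicontinuous because $q$ is open. The sets $(W\times V)\cap E$, with $W\subset X$ open and $V$ a slice, form a base of $E$. By Lemma \ref{lem:slice}, each of them meets each $\Phi(x)$ in a set that is empty or simply connected. Under (a), these intersections are empty or contractible. Theorem \ref{thm:michael2} now shows that $q$ is $2$-soft, and that (a) implies (b).

Apply $n$-softness to the pairs $(D^k,S^{k-1})$ with $k\leq n$. This shows that $q^{-1}(T)\to T$ is bijective on $\pi_k$ for $k<n$ and surjective on $\pi_n$, for every $T$. We obtain the statement about homotopy groups, and also that (b) implies (d). Clearly (b) implies (c).

Finally, each of (c) and (d) gives $\pi_2(q^{-1}(J))=0$ for all $J$. Since $\pi_2\bP(\cH)\cong\Z$ when $\dim\cH\geq2$, Lemma \ref{lem:slice} yields (a).
\end{proof}

\begin{cor}
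The pure state space of a separable primitive $C^*$-algebra is simply connected.
\end{cor}

\begin{proof}
The point $0$ lies in every nonempty open subset of $\Prim(\fA)$. So the map that is the identity at time $0$, and is constant with value $0$ at positive times, is a contraction of $\Prim(\fA)$.
\end{proof}

\section{Infinite-dimensional families and the Global Glimm Property}\label{sec:glimm}

Over an infinite-dimensional parameter space, we imitate Lemma \ref{lem:vector} with hereditary subalgebras in place of vectors. We first show that the Global Glimm Property is exactly what is needed to make hereditary subalgebras almost orthogonal without losing any irreducible representations.

\subsection{Separating hereditary subalgebras}

We say that $a\in\fA$ \emph{covers} $K\subset\Prim(\fA)$ if $a\notin J$ for every $J\in K$. Throughout this section, $K$ and $L$ are compact subsets of $\Prim(\fA)$.

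\begin{defn}
Let $a,b\in\fA_+$ cover $K$ and $L$ respectively. We say that $(a,K)$ and $(b,L)$ can be \emph{$\lambda$-separated} if there are $a'\in\Her(a)_+$ covering $K$ and $b'\in\Her(b)_+$ covering $L$ with $\|p_{a'}p_{b'}\|\leq\lambda$. The algebra has the \emph{separation property} if this is possible for all such data and all $\lambda>0$.
\end{defn}

We will use three elementary observations.

First, if $a\geq0$ covers $K$, then so does $(a-\theta)_+$ for some $\theta>0$. Hence there are positive contractions $c,e$, which are continuous functions of $a$ vanishing near $0$, such that $c$ covers $K$ and $ec=c$. We call $(c,e)$ a \emph{cutoff pair} for $(a,K)$. Note that $e$ fixes a unit vector of $\cH_J$ for every $J\in K$.

Second, for $b\in\fA_+$ and $y=y^*\in\widetilde\fA$, put
\[ b[y]=b\,(byb)_+\,b\in\Her(b)_+. \]
In any representation, every $\xi\in p_{b[y]}\cH$ satisfies $\ip{\xi}{y\xi}\geq0$. Moreover, $b[y]$ acts as a nonzero operator if and only if $\ip{\xi}{y\xi}>0$ for some $\xi\in p_b\cH$. Both statements follow from $\ip{b\zeta}{yb\zeta}=\ip{\zeta}{byb\,\zeta}$ and $(byb)_+\in\Her(b)$.

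Third, suppose that $\fA$ has the Global Glimm Property and that $a\geq0$ covers $K$. Then some $r\in\Her(a)$ with $r^2=0$ covers $K$. More generally, by \cite[Theorem 3.6]{TV}, for each $n$ there is a $*$-homomorphism $C_0((0,1])\otimes M_n\to\Her(a)$ whose image lies in no $J\in K$. The property passes to quotients \cite[Theorem 3.10]{TV}.

\begin{lem}\label{lem:escape}
Let $a'\in\Her(a)_+$ cover $K$. Suppose that for every $J\in L$ there is a unit vector $\eta\in p_b\cH_J$ with $\|p_{a'}\eta\|<\lambda$. Then $(a,K)$ and $(b,L)$ can be $\lambda$-separated.
\end{lem}

\begin{proof}
Let $(c,e)$ be a cutoff pair for $(a',K)$ and put $b'=b[\lambda^2-e^2]$. Then $b'$ covers $L$, since $\|e\eta\|\leq\|p_{a'}\eta\|$. Also $\|p_cp_{b'}\|\leq\|ep_{b'}\|\leq\lambda$.
\end{proof}

\begin{lem}\label{lem:quotient}
Let $c,e\in\Her(a)$ be positive contractions with $ec=c$, and let $c$ and $b\geq0$ cover $K$. Let $I$ be the ideal generated by $b[\lambda^2-e^2]$, and put $K'=\{J\in K:I\subset J\}$. Then:
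\begin{enumerate}[(a)]
\item in every representation of $\fA/I$, we have $\|e\eta\|\geq\lambda\|\eta\|$ for $\eta\in p_b\cH$;
\item if $(c,K')$ and $(b,K')$ can be $\lambda/2$-separated in $\fA/I$, then $(a,K)$ and $(b,K)$ can be $\lambda$-separated in $\fA$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is the second observation above. For (b), lift the element that the separation provides under $c$ to some $h\in\Her(c)_+$. Let $d$ be a strictly positive element of $I$ and put $a'=h+cdc$. We check the hypotheses of Lemma \ref{lem:escape}.

For $J\in K'$ we have $\pi_J(a')=\pi_J(h)\neq0$, and the separation in $\fA/I$ supplies the required vector. For $J\in K\setminus K'$, we have $cdc\notin J$ because $J$ is prime. Since $b[\lambda^2-e^2]\notin J$, some unit vector $\eta\in p_b\cH_J$ satisfies $\|e\eta\|<\lambda$. Then $\|p_{a'}\eta\|\leq\|p_c\eta\|\leq\|e\eta\|<\lambda$.
\end{proof}

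The next lemma is a form of the ideal-filteredness of \cite{TV}.

\begin{lem}\label{lem:link}
Suppose that $\fA$ has the Global Glimm Property and that $a,b\in\fA_+$ both cover $K$. Then there are a contraction $t\in\overline{a\fA b}$ and positive contractions $c,e\in\Her(b)$ such that $c$ covers $K$, $ec=c$ and $t^*te=e$.
\end{lem}

\begin{proof}
By primeness and compactness there are $x_1,\dots,x_n\in a\fA b$ such that $y=\sum_kx_kx_k^*$ covers $K$. Choose $\phi\colon C_0((0,1])\otimes M_n\to\Her(y)$ as in the third observation. Put $s_k=\phi(\mathrm{id}\otimes e_{k1})$ and $z=s_1$. Then $z$ covers $K$ and $s_k^*s_l=\delta_{kl}z^2$.

Let $w=\sum_ks_kx_k\in\overline{a\fA b}$, so that $w^*w=\sum_kx_k^*z^2x_k$. If $w\in J$, then $zyz\in J$, and hence $z\in J$ because $z\in\Her(y)$. So $w$ covers $K$. Take a cutoff pair $(c,e)$ for $(w^*w,K)$, and let $t=wf(w^*w)$, where $f(s)=\min\{s^{-1/2},N\}$ and $N$ is large.
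\end{proof}

We first treat the case $K=L$. The strategy is to pass to a quotient in which one of the two hereditary subalgebras contains a projection covering $K$.

\begin{prop}\label{prop:equal}
Suppose that $\fA$ has the Global Glimm Property and that $a,b\in\fA_+$ both cover $K$. Then $(a,K)$ and $(b,K)$ can be $\lambda$-separated for every $\lambda>0$.
\end{prop}

\begin{proof}
Suppose first that $a$ is a projection. Apply Lemma \ref{lem:quotient} with $c=e=a$, and work in $\fA/I$. There $a$ is bounded below on $p_b\cH_J$, so it maps $p_b\cH_J$ onto $\overline{ab\cH_J}$, and $ab^2a$ covers $K'$. Choose $r\in\Her(ab^2a)$ covering $K'$ with $r^2=0$. For $J\in K'$, there is a unit vector $\eta\in p_b\cH_J$ with $a\eta\in r\cH_J$. Then $r\eta=ra\eta=0$. Lemma \ref{lem:escape}, with $a'=r^*r$, gives the separation in $\fA/I$ that Lemma \ref{lem:quotient} requires.

In general, let $(b_0,k)$ be a cutoff pair for $(b,K)$. Choose $r\in\Her(b_0)$ covering $K$ with $r^2=0$, and put $u=r^*r$ and $v=rr^*$. Then $uv=0$, $ku=u$ and $kv=v$. Lemma \ref{lem:link} gives $t\in\overline{u\fA a}$ and $c,e\in\Her(a)$. Apply Lemma \ref{lem:quotient} to $c$ and $e$, and work in $\fA/I$. There $ke^2k\geq\lambda^2k^2$. Set
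\[ V=tek+(1-k). \]
Since $(1-k)t=0$, we have
\[ V^*V=ke^2k+(1-k)^2\geq\lambda^2k^2+(1-k)^2, \]
so $V^*V$ is invertible. Thus $P=1-V(V^*V)^{-1}V^*$ is a projection. It belongs to $\Her(b)$ because $V-1$ does. From $t^*v=0$ and $(1-k)v=0$ we get $V^*v=0$, and so $Pv=v$. Hence $P$ covers $K'$.

By the first case, $(P,K')$ and $(c,K')$ can be $\lambda/2$-separated in $\fA/I$. The same then holds for $(b,K')$ and $(c,K')$, and Lemma \ref{lem:quotient} completes the proof.
\end{proof}

\begin{thm}\label{thm:separation}
A separable $C^*$-algebra has the Global Glimm Property if and only if it has the separation property.
\end{thm}

\begin{proof}
Assume the Global Glimm Property. Let $a$ cover $K$, let $b$ cover $L$, and suppose that $\|p_ap_b\|\leq\mu$, where $\mu>0$. We show that $(a,K)$ and $(b,L)$ can be $\kappa\mu$-separated, where $\kappa=(1-1/2000)^{1/2}$. Iterating this, starting from $\mu=1$, proves the separation property.

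Choose $r\in\Her(a)$ covering $K$ with $r^2=0$, and put $u=r^*r$ and $v=rr^*$. Let $(c,e)$ be a cutoff pair for $(u,K)$, and let
\[ L'=\{J\in L:\|e\eta\|\geq\tfrac\mu2\|\eta\|\text{ for all }\eta\in p_b\cH_J\}. \]
This set is compact, since it consists of the $J\in L$ that contain $b[\mu^2/4-e^2]$. It is covered by $e$, and hence by $v$. Proposition \ref{prop:equal} gives $v'\in\Her(v)_+$ and $b'\in\Her(b)_+$, both covering $L'$, with $\|p_{v'}p_{b'}\|\leq\mu/32$. Lemma \ref{lem:link} gives a contraction $t\in\overline{v'\fA b'}$ such that $t^*t$ fixes a unit vector of $\cH_J$ for each $J\in L'$. Define
\[ s=\mu^{-1}te,\qquad y=(1+s/4)c,\qquad a'=yy^*\in\Her(a). \]
Then $s=p_vsp_u$ and $\|s\|\leq\mu^{-1}\|p_bp_a\|\leq1$. Since $p_uy=c$, the element $a'$ covers $K$. In any representation, $p_{a'}\cH$ is the graph
\[ \{\xi+s\xi/4:\xi\in p_c\cH\}, \]
in which the two summands are orthogonal. We verify the hypothesis of Lemma \ref{lem:escape}.

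If $J\in L\setminus L'$, take a unit vector $\eta\in p_b\cH_J$ with $\|e\eta\|<\mu/2$. For $\xi\in p_c\cH_J$,
\[ |\ip{\xi+s\xi/4}{\eta}|\leq\|\xi\|\,\|e\eta\|+\tfrac14\|\xi\|\,\|p_a\eta\|\leq\tfrac34\mu\,\|\xi+s\xi/4\|. \]
So $\|p_{a'}\eta\|\leq3\mu/4<\kappa\mu$.

If $J\in L'$, take a unit vector $\eta$ with $t^*t\eta=\eta$. Then $\eta\in p_{b'}\cH_J$, and $\theta=t\eta$ is a unit vector in $p_{v'}\cH_J$. The vector
\[ \chi=\theta-s^*\theta/4=\theta-e\eta/(4\mu) \]
lies in $p_a\cH_J$, is orthogonal to the graph, and has $\|\chi\|^2\leq17/16$. Since $\ip{e\eta}{\eta}\geq\|e\eta\|^2\geq\mu^2/4$, we have $|\ip{\chi}{\eta}|\geq\mu/16-\mu/32=\mu/32$. Therefore
\[ \|p_{a'}\eta\|^2\leq\|p_a\eta\|^2-\frac{|\ip{\chi}{\eta}|^2}{\|\chi\|^2}\leq\Bigl(1-\frac1{1088}\Bigr)\mu^2<\kappa^2\mu^2. \]
This proves the first implication.

Conversely, assume the separation property. Let $a\in\fA_+$, let $\varepsilon>0$, and put $K=\{J:\|a+J\|\geq\varepsilon\}$. It suffices to find $r\in\Her(a)$ covering $K$ with $r^2=0$.

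Separate $(a,K)$ from itself with $\lambda=1/2$ and take cutoff pairs. This gives positive contractions $e,e'\in\Her(a)$ with $\|p_ep_{e'}\|\leq1/2$, each of which fixes a unit vector of $\cH_J$ for every $J\in K$. So the orthogonal elements $u=(e-e')_+$ and $v=(e-e')_-$ both cover $K$.

By primeness and compactness, there are $x_1,\dots,x_n\in u\fA v$ such that $K$ lies in the union of the compact sets $K_k=\{J:\|x_k+J\|\geq2\}$. Fix $0<\lambda<1/\sum_k\|x_k\|$. Separate the pairs $((x_k^*x_k-1)_+,K_k)$ two at a time, and take cutoff pairs. We obtain positive contractions $h_k\in\Her((x_k^*x_k-1)_+)$ such that $\|p_{h_k}p_{h_l}\|\leq\lambda$ for $k\neq l$, and $h_k$ fixes a unit vector of $\cH_J$ for every $J\in K_k$.

Put $r=\sum_kx_kh_k\in\overline{u\fA v}$. Then $r^2=0$. If $\eta$ is a unit vector fixed by $h_k$, then $\|r\eta\|\geq1-\lambda\sum_l\|x_l\|>0$. So $r$ covers $K$.
\end{proof}

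\begin{rem}\label{rem:cross}
Under the separation property, one can also arrange that $\|p_{a'}xp_{b'}\|\leq\lambda$ for all $x$ in a given finite subset of $\widetilde\fA$. Indeed, each $x$ is a linear combination of unitaries. For a unitary $w$, separate $a$ from $wbw^*$ and conjugate back. These estimates survive further shrinking, so the unitaries can be treated one at a time.
\end{rem}

\subsection{Lifting over arbitrary Polish spaces}

In this subsection $\fA$ has the Global Glimm Property, so every primitive ideal is antiliminal. Let $Z$ be Polish and let $f\colon Z\to\Prim(\fA)$ be continuous. A \emph{selection} will mean a continuous map $\rho\colon Z\to\sQ(\fA)$ with $\rho(z)\in\sS_{f(z)}$ for all $z$.

Since $q$ is open and $\sS_J$ is the closure of $q^{-1}(J)$, the map $z\mapsto\sS_{f(z)}$ is lower semicontinuous. Its values are compact convex subsets of the separable Banach space obtained by completing $(\fA^*,\wn{\cdot})$. Theorem \ref{thm:michael1} provides selections $\tau_1,\tau_2,\dots$ whose values are dense in each $\sS_{f(z)}$. The selection $\tau_z=\sum_k2^{-k}\tau_k(z)$ then satisfies
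\begin{equation}\label{eq:faithful}
\tau_z(b)>0\qquad\text{for all }b\in\fA_+\setminus f(z).
\end{equation}

Let $O_m$ be the set of points of $\sQ(\fA)$ that are not the midpoint of two points of $\sQ(\fA)$ at distance at least $1/m$. It is open by compactness, and $\bigcap_mO_m$ is the set of extreme points.

\begin{lem}\label{lem:almostpure}
Given a selection $\rho$, a continuous $\varepsilon\colon Z\to(0,1]$ and $m\geq1$, there is a selection $\rho'$ with values in $O_m$ such that $\wn{\rho'(z)-\rho(z)}<\varepsilon(z)$ for all $z$.
\end{lem}

\begin{proof}
We may assume that $\varepsilon\leq1/(2m)$. Fix $z_0\in Z$ and put $\varepsilon_0=\varepsilon(z_0)/10$. The open ball of radius $\varepsilon_0$ about $\rho(z_0)$ contains a state in $\sV_{f(z_0)}$, and hence a slice $\{\omega:\omega(a)>\gamma\}$ around that state. Let $b$ be strictly positive in $\fA$ and put $d=b[a-\gamma]$. Then $d\notin f(z_0)$. In any representation, a unit vector $\xi\in p_d\cH$ has $\omega_\xi$ in the closure of the slice, so $\wn{\omega_\xi-\rho(z_0)}\leq\varepsilon_0$. After rescaling $d$, we have $\|d+f(z)\|>1$ for $z$ near $z_0$.

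It follows that there are a star-finite open cover $(U_i)_{i\geq1}$ of $Z$, numbers $\varepsilon_i>0$, compact sets $K_i\supset f(U_i)$, and elements $d_i\in\fA_+$ covering $K_i$, such that for $z\in U_i$ we have $9\varepsilon_i<\varepsilon(z)$ and
\begin{equation}\label{eq:diagonal}
\wn{\omega_\xi-\|\xi\|^2\rho(z)}\leq2\varepsilon_i\|\xi\|^2\qquad(\xi\in p_{d_i}\cH).
\end{equation}
Here and below, $\cH$ is an arbitrary representation.

For each pair $i<j$ with $U_i\cap U_j\neq\emptyset$, apply Theorem \ref{thm:separation} and Remark \ref{rem:cross} to $1,a_1,\dots,a_N$, with $N$ large. This shrinks $d_i$ and $d_j$ so that
\begin{equation}\label{eq:offdiagonal}
|\ip{\xi}{\eta}|,\ \wn{\omega_{\xi,\eta}}\leq4^{-j}\varepsilon_j\|\xi\|\,\|\eta\|\qquad(\xi\in p_{d_i}\cH,\ \eta\in p_{d_j}\cH).
\end{equation}
By star-finiteness, each $d_i$ is changed only finitely often. The estimates already obtained are preserved, and $d_i$ still covers $K_i$.

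Let $(t_i)$ be a partition of unity with $t_i=0$ outside $U_i$, and put $h_z=\sum_it_i(z)d_i$. Then $h_z\notin f(z)$. Fix $z$ and let $\delta=\max\{\varepsilon_i:z\in U_i\}$. Consider a sum $\xi=\sum\xi_i$ over the indices with $z\in U_i$, where $\xi_i\in p_{d_i}\cH$, and put $M=\sum\|\xi_i\|^2$. As in Lemma \ref{lem:vector}, the estimates \eqref{eq:diagonal} and \eqref{eq:offdiagonal} give
\[ \bigl|\|\xi\|^2-M\bigr|\leq\tfrac29\delta M,\qquad\wn{\omega_\xi-\|\xi\|^2\rho(z)}\leq(2+\tfrac49)\delta M\leq6\delta\|\xi\|^2. \]
Every vector of $p_{h_z}\cH$ is a limit of such sums. Passing to GNS representations, we see that the face
\[ F_z=\{\omega\in\sQ(\fA):\omega(p_{h_z})=1\} \]
lies within distance $6\delta<\varepsilon(z)$ of $\rho(z)$. Its diameter is therefore less than $1/m$, and since it is a face, $F_z\subset O_m$.

By \eqref{eq:faithful}, we may define $\rho'(z)(x)=\tau_z(h_zxh_z)/\tau_z(h_z^2)$. This is a state in $F_z$ that vanishes on $f(z)$, and it depends continuously on $z$.
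\end{proof}

\begin{thm}\label{thm:soft}
If a separable $C^*$-algebra has the Global Glimm Property, then $q$ is soft.
\end{thm}

\begin{proof}
Let $X,Y,f,g$ be as in the definition of softness. By Theorem \ref{thm:michael1}, $g$ extends to a selection $\rho_0$ on $X$. We now work over $Z=X\setminus Y$.

Choose a sequence $(b_m)$ in $\fA_+$ such that every ideal is generated by the $b_m$ that it contains. For example, take the elements $(x_n-1/k)_+$, where $(x_n)$ is dense in $\fA_+$. List as $G_1,G_2,\dots$ the open subsets
\[ Z\times O_m\qquad\text{and}\qquad\{(z,\omega):\omega(b_m)>0\text{ or }\tau_z(b_m)<1/k\}\qquad(m,k\geq1) \]
of $Z\times\sQ(\fA)$. Any selection $\rho$ can be approximated, within any continuous $\varepsilon\colon Z\to(0,1]$, by one whose graph lies in a given $G_j$. For sets of the first kind this is Lemma \ref{lem:almostpure}. For the second kind, use $(1-\varepsilon/3)\rho+(\varepsilon/3)\tau$.

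Put $\varepsilon_0(z)=\min\{1,\dist(z,Y)\}$. Recursively choose a selection $\rho_j$ with graph in $G_j$ and $\wn{\rho_j-\rho_{j-1}}<\varepsilon_{j-1}/2$. Then choose a positive continuous function $\varepsilon_j\leq\varepsilon_{j-1}/2$ such that $(z,\omega)\in G_j$ whenever $\wn{\omega-\rho_j(z)}\leq\varepsilon_j(z)$. The $\rho_j$ converge uniformly to a selection $\varphi$ with $\wn{\varphi-\rho_j}\leq\varepsilon_j$ for all $j\geq0$. So the graph of $\varphi$ lies in every $G_j$.

Thus $\varphi(z)$ is an extreme point of $\sQ(\fA)$ that vanishes on $f(z)$. By \eqref{eq:faithful}, it is positive on every $b_m\notin f(z)$. It is therefore a pure state with $q(\varphi(z))=f(z)$. Finally, $\wn{\varphi-\rho_0}\leq\varepsilon_0$ shows that $\varphi$ and $g$ glue to a continuous map on $X$.
\end{proof}

\begin{cor}
Let $\fA$ and $\fB$ be separable and have the Global Glimm Property. Every homeomorphism $\Prim(\fA)\to\Prim(\fB)$ lifts to a homotopy equivalence $\sP(\fA)\to\sP(\fB)$. If $\Prim(\fA)$ is Hausdorff, then $q$ is a homotopy equivalence.
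\end{cor}

\begin{proof}
Softness gives maps in both directions over the primitive ideal space. Applied to $(X\times[0,1],X\times\{0,1\})$, it also shows that any two lifts of the same map are homotopic. For the last statement, a Hausdorff $\Prim(\fA)$ is Polish, so its identity map lifts.
\end{proof}

\subsection{A converse}

\begin{thm}\label{thm:converse}
Let $\fA$ be separable and nowhere scattered, with $\Prim(\fA)$ Hausdorff. The following are equivalent: $\fA$ has the Global Glimm Property; $q$ is soft; $q$ has a continuous section.
\end{thm}

\begin{proof}
By Theorems \ref{thm:soft} and \ref{thm:separation}, it remains to deduce the separation property from a section. Take $\pi_J$ to be the GNS representation of the value of the section at $J$, with cyclic vector $\Omega_J$, and write $x_J=\pi_J(x)\Omega_J$. The functions $J\mapsto\ip{x_J}{y_J}$ are continuous, and every vector of $\cH_J$ has the form $x_J$. By the Dauns--Hofmann theorem, we may multiply elements of $\fA$ by bounded continuous functions on $\Prim(\fA)$.

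Let $a$ cover $K$, let $b$ cover $L$, and let $\delta>0$. Choose $x^1,\dots,x^n\in a\fA$ with $\sum_i\|x^i_J\|^2\geq1$ on $K$, and let $T_J=\sum_i|x^i_J\rangle\langle x^i_J|$. For $J\in L$, the operator $\pi_J(b)$ has infinite rank. So there is $y\in b\fA$ such that $y_J$ is a unit vector orthogonal to all the $x^i_J$. Using continuity and a partition of unity, we obtain $y^1,\dots,y^m\in b\fA$ with
\[ \sum_k\|y^k_J\|^2=1,\qquad\sum_k\ip{y^k_J}{T_Jy^k_J}<\delta^2/n\qquad(J\in L). \]

Fix $J\in K\cup L$, and let $R$ be the spectral projection of $T_J$ for $[\delta/n,\infty)$. Since $T_J$ has rank at most $n$, we have $\sum_i\|(1-R)x^i_J\|^2<\delta$. Since $R\leq(n/\delta)T_J$, we have $\sum_k\|Ry^k_J\|^2<\delta$ if $J\in L$. By Kadison's transitivity theorem, some positive contraction $h\in\fA$ agrees with $R$ on the span of the $x^i_J$ and the $y^k_J$. Thus
\[ \sum_i\|(1-h)x^i_J\|^2<\delta,\qquad\text{and}\qquad\sum_k\|hy^k_J\|^2<\delta\quad\text{if }J\in L. \]
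These conditions are open in $J$ and convex in $h$. A partition of unity therefore gives one positive contraction $h$ for which they hold on all of $K\cup L$.

Now $a'=a[\delta-(1-h)^2]$ covers $K$ and $b'=b[\delta-h^2]$ covers $L$. Moreover,
\[ \|p_{a'}p_{b'}\|\leq\|p_{a'}(1-h)\|+\|hp_{b'}\|\leq2\sqrt\delta.\qedhere \]
\end{proof}

\section{A field of CAR algebras with no field of pure states}\label{sec:example}

In this section we show that the equivalent conditions of Theorem \ref{thm:converse} can fail. We twist an infinite chain of spin-$1/2$ particles by its group of Pauli operators.

\subsection{A Borsuk--Ulam lemma}

Let
\[ M=\prod_{i\geq1}S^{2^{i-1}},\qquad G=\prod_{i\geq1}\Z/2,\qquad X=M/G=\prod_{i\geq1}\R P^{2^{i-1}}, \]
where each factor of $G$ acts antipodally on the corresponding sphere. Write $p\colon M\to X$ for the quotient map. For a finite set $S$ of indices, let $\chi_S\colon G\to\{\pm1\}$ be the product of the sign characters of the factors in $S$. The following is the argument of \cite{Dra}.

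\begin{lem}\label{lem:BU}
For each nonempty finite $S$, let $F_S\colon M\to\R$ be a continuous function with $F_S(gy)=\chi_S(g)F_S(y)$. Then the functions $F_S$ have a common zero.
\end{lem}

\begin{proof}
By compactness, it suffices to consider the sets $S\subset\{1,\dots,N\}$ for a fixed $N$. Freeze the coordinates with $i>N$. Then $F_S$ is a section of a real line bundle $L_S$ over $\prod_{i\leq N}\R P^{2^{i-1}}$. The mod $2$ cohomology of this space is $\mathbb F_2[x_1,\dots,x_N]/(x_i^{2^{i-1}+1})$, and $w_1(L_S)=\sum_{i\in S}x_i$. The top Stiefel--Whitney class of $\bigoplus_SL_S$ is thus
\[ \prod_{S\neq\emptyset}\ \sum_{i\in S}x_i. \]
Order monomials lexicographically with $x_N>\dots>x_1$. Exactly $2^{i-1}$ of the sets $S$ have largest element $i$, so the leading monomial of this product is $\prod_ix_i^{2^{i-1}}$, with coefficient $1$. This monomial is not in the ideal of relations, so the class is nonzero. Hence the section $(F_S)_S$ vanishes somewhere.
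\end{proof}

\subsection{The algebra}

Let $\fB=\bigotimes_{n\geq1}M_2(\C)$ be the CAR algebra, with tracial state $\mathrm{tr}$. Let the $(2n-1)$st factor of $G$ act by conjugation with the Pauli matrix $\sigma^3$ on site $n$, and the $2n$th factor by conjugation with $\sigma^1$ on site $n$. These automorphisms commute and define a continuous action $\alpha$ of $G$.

On one site, the matrices $1,\sigma^1,\sigma^2,\sigma^3$ transform by the four characters of $(\Z/2)^2$. So the finite tensor products of Pauli matrices can be indexed by finite sets $S$ in such a way that
\[ \alpha_g(\sigma_S)=\chi_S(g)\sigma_S,\qquad\sigma_\emptyset=1. \]
They are self-adjoint, are orthonormal with respect to $\mathrm{tr}$, and span a dense subspace of $\fB$. Define
\[ \fA=\{a\in C(M,\fB):a(gy)=\alpha_g(a(y))\text{ for all }g\in G,\ y\in M\}. \]

\begin{thm}\label{thm:example}
The algebra $\fA$ is separable, unital and nuclear, $\Prim(\fA)\cong X$, and every primitive quotient is isomorphic to $\fB$. In particular, $\fA$ is nowhere scattered and $q$ is a weak homotopy equivalence. However:
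\begin{enumerate}[(a)]
\item every self-adjoint element of $\fA$ is a scalar in some primitive quotient, so $\fA$ has no full square-zero element and does not have the Global Glimm Property;
\item there is no continuous $s\colon X\to\sP(\fA)$ with $qs$ homotopic to the identity.
\end{enumerate}
\end{thm}

\begin{proof}
The algebra is the fixed point algebra of a compact group acting on the separable, unital, nuclear algebra $C(M,\fB)$, so it has the same three properties.

Evaluation at any $y\in M$ maps $\fA$ onto $\fB$. Indeed, $G$ acts freely, so $gy\mapsto\alpha_g(b)$ is a continuous map on the orbit of $y$. Extend it to $M$ and average over $G$. The center of $\fA$ contains $C(X)$, and $\|a(y)\|$ is a continuous function of $p(y)$. Hence every irreducible representation factors through an evaluation. Since $\fB$ is simple, the primitive ideals are the kernels of the evaluations, and $\Prim(\fA)\cong X$. The map $q$ is a weak equivalence by Theorem \ref{thm:finite}.

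(a) Given $a=a^*\in\fA$, apply Lemma \ref{lem:BU} to $F_S(y)=\mathrm{tr}(\sigma_Sa(y))$. At a common zero $y$, the element $a(y)$ is a scalar.

Now let $r\in\fA$ satisfy $r^2=0$, and choose $y$ such that $r(y)+r(y)^*=\lambda1$. Multiplying by $r(y)$ gives $r(y)r(y)^*=\lambda r(y)$. The square of this positive element is zero, so $r(y)=0$. Thus $r$ is not full, and the Global Glimm Property fails for the element $1$.

(b) Suppose that $s$ exists. The map $p$ is a product of covering maps, so homotopies lift uniquely along it. Lifting a homotopy from the identity to $qs$, starting at the identity of $M$, gives a $G$-equivariant map $\theta\colon M\to M$ with $p\theta=qsp$. For each $y\in M$ there is then a unique pure state $\psi_y$ of $\fB$ with
\[ s(p(y))(a)=\psi_y\bigl(a(\theta(y))\bigr)\qquad(a\in\fA). \]
Uniqueness gives $\psi_{gy}\circ\alpha_g=\psi_y$.

The map $y\mapsto\psi_y$ is weak$^*$ continuous. To see this, fix $y_0\in M$ and $b\in\fB$, and choose $a\in\fA$ with $a(\theta(y_0))=b$. Then $|\psi_y(b)-s(p(y))(a)|\leq\|b-a(\theta(y))\|$, which tends to $0$ as $y\to y_0$.

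Apply Lemma \ref{lem:BU} to $F_S(y)=\psi_y(\sigma_S)$. At a common zero we have $\psi_y=\mathrm{tr}$, which is not pure. This is a contradiction.
\end{proof}

\appendix
\section{Topological background}\label{sec:appendix}

We collect here the results from general topology that were used above.

\subsection{Absolute retracts}

A separable metrizable space $E$ is an \emph{absolute retract} if every continuous map into $E$ from a closed subset of a separable metrizable space extends to the whole space. Such a space is contractible. Dugundji's theorem \cite{Dug} states that nonempty convex subsets of normed spaces have this extension property.

A family of subsets of $E$ is \emph{discrete} if every point has a neighborhood that meets at most one member. Two maps into $E$ are \emph{$\mathcal U$-close}, for an open cover $\mathcal U$, if at each point their two values lie in a common member of $\mathcal U$.

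\begin{thm}[Toru\'nczyk \cite{Tor}]\label{thm:torunczyk}
Let $E$ be a Polish absolute retract. Suppose that, for every open cover $\mathcal U$ of $E$, every continuous map $\coprod_{n\geq1}[0,1]^n\to E$ is $\mathcal U$-close to a continuous map $g$ for which the family $(g([0,1]^n))_n$ is discrete. Then $E$ is homeomorphic to $\ell^2$.
\end{thm}

A cover is \emph{star-finite} if each member meets only finitely many others. Every open cover of a separable metrizable space has a countable star-finite open refinement \cite[\S5.3]{Eng}.

\subsection{Continuous selections}

Let $X$ be metrizable, and let $\Phi$ assign to each $x\in X$ a nonempty subset of a space $E$. One says that $\Phi$ is \emph{lower semicontinuous} if $\{x:\Phi(x)\cap O\neq\emptyset\}$ is open for every open $O\subset E$. A \emph{selection} is a continuous map $\varphi$ with $\varphi(x)\in\Phi(x)$ for all $x$ in its domain.

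\begin{thm}[{Michael \cite[Theorem $3.2''$, Proposition 1.4, Lemma 5.2]{Mic1}}]\label{thm:michael1}
Let $E$ be a separable Banach space, and let $\Phi$ be lower semicontinuous with closed convex values. Then every selection on a closed subset of $X$ extends to $X$. Moreover, there is a sequence of selections whose values at each $x$ are dense in $\Phi(x)$.
\end{thm}

\begin{thm}[{Michael \cite[Theorem 1.2]{Mic2}}]\label{thm:michael2}
Let $\dim X\leq n$, let $E$ be completely metrizable, and let $\Phi$ be lower semicontinuous with closed, $(n-1)$-connected values. Suppose that every neighborhood $O$ of a point of $E$ contains a neighborhood $O'$ of that point with the following property: for all $x\in X$ and $k<n$, every map $S^k\to O'\cap\Phi(x)$ is null-homotopic in $O\cap\Phi(x)$. Then every selection on a closed subset of $X$ extends to $X$.
\end{thm}

\end{document}
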